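\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\operatorname{Lie}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
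\numberwithin{equation}{section}
\setlist[enumerate,1]{font=\normalfont}

\title[Steady solitons from ancient Ricci flows]{Steady Ricci solitons with prescribed asymptotics and without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct complete noncollapsed steady gradient Ricci solitons out of ancient Ricci flows. Take any noncollapsed Type I ancient flow on a closed manifold, or any asymptotically conical shrinking soliton. We show that its product with a shrinking cylinder $\R\times\Sph^p$, $p\ge2$, is a rescaled limit of such steady solitons. In particular, every closed shrinking soliton is a factor of the cross-section at infinity of a steady soliton. All of our solitons are strictly linearly stable. By prescribing one more term at infinity, we obtain simply connected steady solitons with trivial isometry group in every dimension $n\geq 8$. The proof solves the soliton equation to high order at infinity, where it is parabolic, and removes the remaining error with a maximum principle.
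\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and the main results}

A \emph{steady gradient Ricci soliton} is a complete Riemannian manifold $(M^n,g)$ with a function $f$ such that $\Ric+\nabla^2f=0$. Its \emph{canonical flow} is the Ricci flow $g(t)=\Phi_t^*g$, where $\Phi_t$ is the flow of $\nabla f$. When the curvature decays, the level sets of $f$ move approximately by Ricci flow, with $f$ playing the role of time. Elliptic equations on the soliton thus become parabolic equations on its cross-section at infinity.

Law \cite{Law1} made this precise for the linear equation $\Delta u-\inner{\nabla f}{\nabla u}=0$ on asymptotically paraboloidal manifolds. Solutions of polynomial growth separate variables at infinity, and they are counted by the eigenfunctions of the cross-section. Here we take up the existence problem for the soliton equation itself. Which ancient flows and shrinking solitons can be prescribed at infinity of a complete steady soliton? Must the symmetries of the cross-section extend to the interior?

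Earlier results point towards rigidity. Brendle \cite{Bre13,Bre14} proved that the Bryant soliton is the only positively curved steady soliton asymptotic to a round cylinder, and Chan and Lai \cite{CL} have removed the curvature hypothesis. Law \cite{Law2} showed that if the cross-section is a spherical space form and the soliton is strictly linearly stable, then every Killing field of the cross-section extends. See \cite{Deng} for a classification in dimension four under a curvature sign condition.

The known constructions also rely on symmetry. They reduce the equation to an ODE \cite{Bry,Ivey,DW,App}, or work with K\"ahler metrics, for which $J\nabla f$ is a Killing field \cite{Cao,CD}, or take limits of symmetric expanders \cite{Lai,CLL}. To our knowledge, all simply connected examples so far that are not Ricci-flat have continuous symmetries, and all noncollapsed examples with a closed cross-section have an Einstein one.

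We show that neither feature is general. A metric is \emph{noncollapsed} if there is $v>0$ such that every ball of radius $r$ on which $|\Rm|\le r^{-2}$ has volume at least $vr^{n}$; for a flow, $v$ is independent of time. Following \cite{Der15,Law2}, a steady soliton is \emph{strictly linearly stable} if there is $c>0$ with
\[
\int_M\big(|\nabla k|^2-2\Rm(k,k)\big)e^{-f}\ge c\int_M|k|^2e^{-f}
\]
for all compactly supported symmetric $2$-tensors $k$. We call an ancient Ricci flow $(\Sigma,h(t))_{t\le0}$ on a connected manifold \emph{admissible} if one of the following holds:
\begin{enumerate}[label=(\Roman*)]
\item $\Sigma$ is closed, and the flow is noncollapsed and of Type I, that is, $|\Rm|\le C(1+|t|)^{-1}$.
\item The flow is generated by a complete, asymptotically conical gradient shrinking soliton.
\end{enumerate}
In both cases $|t|^{-1}h(t)$ converges modulo diffeomorphisms, as $t\to-\infty$, to a shrinking soliton $(\Sigma,h_\infty)$; see Lemma \ref{lem:periodic}. Let $(B^{p+1},g_B)$ be the Bryant soliton, with potential $-\rho$ normalized by $R_B+|\nabla\rho|^2=1$ and $\min\rho=1$. Define
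\begin{equation}\label{eq:model}
\bar g=g_B+\eps^{-1}h(-\eps\rho)\ \text{ on }B\times\Sigma,\qquad
\gamma(t)=2(p-1)|t|\,g_{\Sph^p}+h(t)\ \text{ on }\Sph^p\times\Sigma .
\end{equation}
Note that $\gamma(t)$, $t<0$, is a Ricci flow.

\begin{theorem}[Main theorem]\label{thm:main}
Let $(\Sigma,h(t))$ be admissible and let $p\ge2$. For every sufficiently small $\eps>0$, there is a complete steady gradient Ricci soliton $(g_\eps,f_\eps)$ on $M=\R^{p+1}\times\Sigma$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item It is noncollapsed and strictly linearly stable, with $R\ge C^{-1}\rho^{-1}$ and $|\Rm|\le C\rho^{-1}$.
\item The quantity $|g_\eps-\bar g|+|f_\eps+\rho|$ is at most $C\eps^{1/4}$ and tends to zero as $\rho\to\infty$.
\item There is $x_0\in\Sigma$ such that, for any $y_j\to\infty$ in $B$, the pointed manifolds $(M,\rho(y_j)^{-1}g_\eps,(y_j,x_0))$ subconverge smoothly to
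\[
\big(\R\times\Sph^p\times\Sigma,\ dz^2+2(p-1)g_{\Sph^p}+h_\infty\big).
\]
If $\Sigma$ is closed, this holds along every divergent sequence in $M$.
\item As $\eps\to0$, the rescaled canonical flows $\eps g_\eps\big((t+1)/\eps\big)$, $t<0$, based at $(y_\eps,x_0)$ with $\rho(y_\eps)=\eps^{-1}$, converge smoothly in the pointed sense to $dz^2+\gamma(t)$.
\end{enumerate}
\end{theorem}

The theorem requires no symmetry, stability, integrability or curvature sign of $\Sigma$. For self-similar flows of Einstein metrics, warped product solitons with these asymptotics go back to Ivey \cite{Ivey} and Dancer--Wang \cite{DW}. Other inputs include the non-Einstein shrinkers of Koiso and Cao \cite{Koi,Cao}, the conical shrinkers of \cite{FIK}, and the ancient flows that emerge from unstable closed shrinkers \cite{Kro}. The sphere factor cannot be dropped in general: regular level sets of a proper potential bound compact manifolds, and $\mathbb{CP}^2$ does not.

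Stable solitons have been proposed as a realistic target for classification \cite{Law2}. By Theorem \ref{thm:main}, a list of the noncollapsed, strictly linearly stable steady solitons of dimension $n$ would contain a list of all closed shrinkers of dimension $n-3$. Our next two results show that stability does not force symmetry either.

\begin{theorem}\label{thm:nosym}
For every $n\ge8$, there is a complete, simply connected, noncollapsed, strictly linearly stable steady gradient Ricci soliton of dimension $n$ whose isometry group is trivial. It has bounded curvature and is asymptotic to the cylinder over a closed Einstein manifold of positive scalar curvature.
\end{theorem}

\begin{theorem}\label{thm:homog}
For every $n\ge6$, there is a complete, noncollapsed, strictly linearly stable steady gradient Ricci soliton on $\R^4\times\Sph^{n-4}$ which is asymptotic to the cylinder over the homogeneous Einstein manifold $\Sph^3\times\Sph^{n-4}$, but admits no isometric action of cohomogeneity one.
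\end{theorem}

In particular, the symmetry principle of \cite{Law2} does not extend from spherical space forms to homogeneous Einstein cross-sections. We do not address whether our solitons occur as singularity models of compact Ricci flows.

\subsection{Overview of the proof}

The proof of Theorem \ref{thm:main} has two steps:
\begin{itemize}
\item \textbf{Approximation (A):} We modify $\bar g$ so that its error in the soliton equation is small and decays at any prescribed polynomial rate.
\item \textbf{Correction (C):} We remove this error and show that the resulting soliton is gradient.
\end{itemize}

\subsubsection{The model}
Writing a Ricci flow as an approximate solution of an elliptic equation in higher dimension is an idea of Perelman \cite[Section 6]{Per}, developed for solitons by Cabezas-Rivas and Topping \cite{CRT}. Its counterpart for mean curvature flow is Ilmanen's elliptic regularization \cite{Ilm}. In $\bar g$, the time axis is replaced by a Bryant soliton, whose potential serves as the time variable. This closes up the space-time smoothly near $t=0$.

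\subsubsection{Solving at infinity}
The error of $\bar g$ has size $\eps^2$ where $\rho\approx\eps^{-1}$. This is just too large, since it could move the tip of $B$ by a definite distance. We cancel it with Perelman's term $R\,d\rho^2$ and a solution of the linearized Ricci flow on $\Sigma$. We then improve the decay by repeatedly solving the linearized flow along $\gamma(t)$. These equations are posed from $t=-\infty$ with no condition at the final time, so neutral and unstable modes of $\Sigma$ cause no obstruction. Improving an approximate soliton at infinity before solving globally is also the strategy of \cite{CD} in the K\"ahler setting.

\subsubsection{The maximum principle}
For rapidly decaying tensors, the drift term dominates the curvature of $\Sigma$. The positive curvature of $B$ gives a supersolution near the tip. Together these yield a right inverse for the linearized operator, with bounds independent of $\eps$. Weighted maximum principles for this operator were used by Brendle \cite{Bre13,Bre14} for uniqueness, and by Deruelle \cite{Der16} to deform expanders. As in the deformation theory of expanders \cite{Der16,BC}, we first allow an arbitrary soliton vector field and recover the potential afterwards.

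\subsubsection{Breaking symmetry}
For $p\ge3$, the slowest nonconstant drift-harmonic functions on $B$ grow at the sublinear rate $\lambda=\frac{p}{2(p-1)}$ \cite{Law1}. Multiplying their asymptotic profiles by tensors in the kernel of the Lichnerowicz Laplacian of $\Sigma$ gives decaying linearized solutions, which we can prescribe in step (A). On K\"ahler--Einstein manifolds, such tensors come from harmonic $(1,1)$-forms, as in \cite{CHI}. Cubic surfaces have enough of them to destroy every symmetry.

\subsection*{Organization}
Section \ref{sec:geom} describes the model and Section \ref{sec:analysis} develops the linear tools. In Section \ref{sec:top} we reduce Theorem \ref{thm:main} to steps (A) and (C), which are carried out in Sections \ref{sec:approx} and \ref{sec:exact}. Theorems \ref{thm:nosym} and \ref{thm:homog} are proved in Section \ref{sec:sym}.

\section{Geometry of the model}\label{sec:geom}

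Our curvature convention is $\Rm(g)=\Ric$, and we write $\Rm(k,k)=\inner{\Rm(k)}{k}$. The Lichnerowicz Laplacian is $\Delta_Lk=\Delta k+2\Rm(k)-\Ric\circ k-k\circ\Ric$ on symmetric $2$-tensors, $\Delta-\Ric$ on $1$-forms, and $\Delta$ on functions. For a vector field $X$, set $\Delta_X=\Delta-\nabla_X$. A prime denotes $\del_\rho$.

\subsection{The Bryant soliton}

The Bryant soliton \cite{Bry} (see also \cite{Chow}) has positive sectional curvature, and $R_B$ is comparable to $\rho^{-1}$. It satisfies
\begin{equation}\label{eq:bryant}
\Ric_B=\nabla^2\rho,\qquad \Delta\rho+|\nabla\rho|^2=R_B+|\nabla\rho|^2=1.
\end{equation}
Away from the tip, $g_B=|\nabla\rho|^{-2}d\rho^2+a(\rho)^2g_{\Sph^p}$. For all $j\ge0$,
\begin{equation}\label{eq:bryantasy}
\del_\rho^jR_B=O(\rho^{-1-j}),\qquad \del_\rho^j\Big(\frac{a^2}{2(p-1)\rho}-1\Big)=O(\rho^{-\frac12-j}).
\end{equation}
The first estimate follows from Shi's estimates \cite{Shi}, since $|\nabla\rho|^2\del_\rho$ is the backward time derivative along the canonical flow. For the second, the radial and tangential Ricci eigenvalues are $-\frac12R_B'$ and $\ell_B=\frac1p(R_B+\frac12R_B')$. The Gauss equation gives $(p-1)a^{-2}=\ell_B+O(\rho^{-2})$, and the soliton equation gives $|\nabla\rho|^2(a^2)'=2\ell_Ba^2$. Hence $(a^2)'=2(p-1)+O(\rho^{-1})$, with the corresponding bounds on derivatives. We also see that the radial sectional curvatures are $O(\rho^{-2})$.

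\begin{lemma}\label{lem:q}
Let $q$ be twice the largest eigenvalue of $\Ric_B$. Then $2\Rm_B(k,k)\le q|k|^2$ for all symmetric $k$. Moreover, $q<R_B$ everywhere, and $\rho q\to1$ as $\rho\to\infty$.
\end{lemma}
\begin{proof}
Choose an orthonormal eigenbasis $e_i$ of $k$, with eigenvalues $k_i$ and sectional curvatures $K_{ij}>0$. Then
\[
\Rm_B(k,k)=\sum_{i\ne j}K_{ij}k_ik_j\le\sum_i\Ric_B(e_i,e_i)k_i^2.
\]
In any orthonormal basis, $R_B-2\Ric_B(e_1,e_1)$ is the sum of the $K_{ij}$ over distinct $i,j\neq1$. This is positive because $p\ge2$. The limit follows from $\ell_B\sim(p-1)a^{-2}\sim(2\rho)^{-1}$.
\end{proof}

\subsection{Admissible flows}

A shrinker $(\Sigma,h_\infty,\phi)$, normalized by $\Ric+\nabla^2\phi=\frac12h_\infty$, generates the flow $h_*(t)=(1-t)\Psi_t^*h_\infty$. Here $\Psi_t$ is the flow of $\nabla\phi$ for time $-\log(1-t)$. In case (II) we normalize so that $h=h_*$. In that case we only use that $h_\infty$ has bounded geometry and that its curvature tends to zero at infinity.

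\begin{lemma}\label{lem:periodic}
Let $(\Sigma,h(t))$ be admissible and put $I=[1-e,0]$. There are a shrinker $(\Sigma,h_\infty,\phi)$ and diffeomorphisms $\theta_j$ of $\Sigma$ such that, as $j\to\infty$,
\[
e^{-j}\theta_j^*h\big(1-e^j(1-t)\big)\to h_*(t)\ \text{ smoothly on }\Sigma\times I,\qquad \theta_{j+1}^{-1}\theta_j\to\Psi_{1-e}\ \text{ smoothly}.
\]
In case \textup{(II)}, both limits are equalities.
\end{lemma}
\begin{proof}
In case (II), take $\theta_j=\Psi_{1-e^j}^{-1}$.

In case (I), Perelman's distance estimate \cite[Lemma 8.3]{Per} bounds the diameter of $h(t)$ by $C\sqrt{1+|t|}$. By noncollapsing, the metrics $|t|^{-1}h(t)$ subconverge modulo diffeomorphisms to a metric on $\Sigma$. Chan, Ma and Zhang \cite[Theorem 1.8 and Corollary 1.3]{CMZ} proved that such a limit is a shrinker, and that all blow-downs of $h$ converge to the flow it generates. This gives $\theta_j$ satisfying the first limit.

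Comparing the $j$-th flow at time $1-e$ with the $(j+1)$-st at time $0$, we see that the smooth distance from $\Psi_{1-e}\theta_j^{-1}\theta_{j+1}$ to the isometry group of $h_\infty$ tends to zero. This group is compact and commutes with $\Psi_t$. Composing $\theta_2,\theta_3,\dots$ in turn with suitable isometries gives the second limit.
\end{proof}

\subsection{Conventions}

Fix an admissible flow and $p\ge2$, and let $\eps\le\frac14$. Constants are independent of $\eps$ unless we say otherwise. On $M=B\times\Sigma$, put
\[
t=-\eps\rho,\qquad \tau=1+\eps\rho,\qquad \sigma=\rho+\eps^{-1}=\eps^{-1}\tau,\qquad H=\eps^{-1}h(t).
\]
Thus $\bar g=g_B+H$ and $H'=2\Ric_H$. Shi's estimates give
\begin{equation}\label{eq:shi}
|\nabla_H^i\del_\rho^j\Rm_H|_H\le C_{ij}\,\sigma^{-1-j-\frac i2}.
\end{equation}
Let $N=\Sph^p\times\Sigma$. On $\{\rho\ge2\}=[2,\infty)\times N$, define
\[
\gamma_\rho=\eps^{-1}\gamma(t)=2(p-1)\rho\,g_{\Sph^p}+H,\qquad g_0=d\rho^2+\gamma_\rho .
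\]
Let $D$ be the Levi-Civita connection of $\gamma_\rho$ along the level sets, extended so that $\del_\rho$ is parallel. On tensors, $\del_\rho$ means the Lie derivative. Together, $D$ and $\del_\rho$ form a connection $\nabla^0$ on $\{\rho\geq2\}$. We write $\bar\nabla$ for the Levi-Civita connection of $\bar g$.

\begin{definition}
Let $A$ be a finite sum of products of powers of $\eps,\rho,\tau$. An $\eps$-dependent tensor $T$ belongs to $\O(A)$ if, for all $i,j\ge0$,
\[
|\bar\nabla^iT|\le C_iA\ \text{ on }\{\rho\le3\},\qquad
|D^i\del_\rho^jT|_{g_0}\le C_{ij}A\rho^{-j-\frac i2}\ \text{ on }\{\rho\ge2\}.
\]
We use the same notation for tensors defined on part of $M$.
\end{definition}

Contractions of elements of $\O(A)$ and $\O(A')$ lie in $\O(AA')$. By \eqref{eq:bryantasy} and \eqref{eq:shi}, we have $d\rho\in\O(1)$, $\Rm_B\in\O(\rho^{-1})$ and $\Rm_H\in\O(\sigma^{-1})$.

We also use the product connection $\nabla^\times$ on $M$. In the directions of $B$, it is the Levi-Civita connection of $g_B$ on $TB$ and trivial on $T\Sigma$. In the directions of $\Sigma$, it is that of $H$ on $T\Sigma$ and trivial on $TB$.

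\begin{lemma}\label{lem:conn}
\begin{enumerate}[label=(\alph*)]
\item On $\{\rho\ge2\}$,
\[
\bar g-g_0\in\O(\rho^{-1/2}),\qquad \bar\nabla-\nabla^0\in\O(\rho^{-1}),\qquad \Rm_{\bar g}-\Rm_{\gamma_\rho}\in\O(\rho^{-3/2}).
\]
On $M$, the tensors $\Rm_{\bar g}$ and $\bar\nabla^2\rho$ lie in $\O(\rho^{-1})$. The operator $\bar\nabla$ maps $\O(A)$ to $\O(A\rho^{-1/2})$, and $\Lie_{\nabla\rho}$ maps $\O(A)$ to $\O(A\rho^{-1})$.
\item Let $\Gamma=\bar\nabla-\nabla^\times$ and $\vartheta=\sigma^{-1/2}+\rho^{-1}$. Then
\[
\Gamma\in\O(\sigma^{-1}),\qquad \nabla^\times\Gamma\in\O(\sigma^{-1}\vartheta),\qquad \Rm_{\bar g}-\Rm_B-\Rm_H\in\O(\sigma^{-1}\vartheta).
\]
\item If $r^2\le\rho(x)$, the $\bar g$-ball of radius $r$ about $x$ has volume at least $C^{-1}r^{\dim M}$. In particular, $\bar g$ has bounded geometry of all orders, uniformly in $\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first claim is \eqref{eq:bryantasy}. The metric induced by $\bar g$ on a level set differs from $\gamma_\rho$ only by a constant scaling of the sphere, so it has the connection $D$. The remaining Christoffel symbols involve only $\del_\rho\bar g\in\O(\rho^{-1})$. The curvature of $\nabla^0$ consists of $\Rm_{\gamma_\rho}$ and the commutator $[\del_\rho,D]$. The latter is linear in $D\Ric(\gamma_\rho)$, so it lies in $\O(\rho^{-3/2})$. The other claims follow, using $\nabla\rho=(1-R_B)\del_\rho$.

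(b) For $U\in TB$ and $v,v'\in T\Sigma$, the nonzero components of $\Gamma$ are
\[
\Gamma(U,v)=\Gamma(v,U)=U(\rho)\Ric_H(v),\qquad \Gamma(v,v')=-\Ric_H(v,v')\nabla\rho .
\]
Differentiate these using \eqref{eq:bryant} and \eqref{eq:shi}. The curvature of $\nabla^\times$ is $\Rm_B+\Rm_H$ plus a term linear in $d\rho\otimes\nabla_H\Ric_H$, and the last estimate follows.

(c) The volume bound holds for balls of radius $r\le\sqrt\rho$ in $B$, and for balls of radius $r\le\sqrt\sigma$ in $(\Sigma,H)$. Over a ball of radius $\sqrt\rho$ in $B$, the metric $H$ changes by a bounded factor.
\end{proof}

\subsection{The error of the model}

For a metric $g$ and a vector field $X$, set $E(g,X)=2\Ric(g)+\Lie_Xg$. We pair $\bar g$ with the vector field
\[
\bar X=-(1-R_H)\nabla\rho .
\]

\begin{lemma}\label{lem:error}
We have $\Delta^{\bar g}_{\bar X}\rho=1$ and
\[
E(\bar g,\bar X)=-2|\Ric_H|^2d\rho^2-|\nabla\rho|^2S,\qquad\text{where } S=H''-H'H^{-1}H'.
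\]
\end{lemma}
\begin{proof}
Let $v=\log\sqrt{\det H}$ in local coordinates on $\Sigma$, so that its gradient along $B$ is $R_H\nabla\rho$. Then $\Delta_{\bar g}\rho=\Delta_B\rho+R_H|\nabla\rho|^2$, and the first claim follows from \eqref{eq:bryant}.

The Gauss, Codazzi and Riccati equations for the fibers give
\begin{align*}
\Ric_{\bar g}|_{TB\times TB}&=\Ric_B-\nabla_B^2v-|\Ric_H|^2d\rho^2,\\
\Ric_{\bar g}|_{TB\times T\Sigma}&=d\rho\otimes(\div_H\Ric_H-d_\Sigma R_H)=-\tfrac12d\rho\otimes d_\Sigma R_H,\\
\Ric_{\bar g}|_{T\Sigma\times T\Sigma}&=\Ric_H-\tfrac12\big(\Delta_B\rho+R_H|\nabla\rho|^2\big)H'-\tfrac12|\nabla\rho|^2S .
\end{align*}
Since $\bar X=\nabla^B(v-\rho)$, the corresponding blocks of $\frac12\Lie_{\bar X}\bar g$ are
\[
\nabla_B^2v-\Ric_B,\qquad \tfrac12d\rho\otimes d_\Sigma R_H,\qquad -\tfrac12(1-R_H)|\nabla\rho|^2H'.
\]
Add these, and use $\Delta_B\rho+|\nabla\rho|^2=1$ and $H'=2\Ric_H$.
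\end{proof}

\section{Analytical machinery}\label{sec:analysis}

\subsection{The Ricci--DeTurck operator}

Fix a background pair $(g,X)$. For a symmetric $2$-tensor $k$ with $|k|\le\frac12$, define
\[
W(k)^c=(g+k)^{ab}\big(\Gamma(g+k)^c_{ab}-\Gamma(g)^c_{ab}\big),\qquad
\D(k)=-E\big(g+k,X-W(k)\big).
\]
The standard expansion of the Ricci--DeTurck operator \cite[Lemma 2.1]{Shi} gives
\begin{equation}\label{eq:expand}
\D(k)=-E(g,X)+Lk+Q(k),\qquad L=\Delta_L-\Lie_X .
\end{equation}
Here $Q(k)$ is a sum of contractions of $k\otimes\nabla^2k$, $\nabla k\otimes\nabla k$ and $\Rm\otimes k\otimes k$, with coefficients that are smooth functions of $k$. The field $X$ does not appear in $Q$. Two further identities follow from the definitions. For a function $u$,
\begin{equation}\label{eq:harmonic}
\Delta^{g+k}_{X-W(k)}u=(g+k)^{ab}\nabla_a\nabla_bu-X(u).
\end{equation}
Also, since the antisymmetric part of $\nabla X$ pairs to zero with $k\circ k$,
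\begin{equation}\label{eq:pairing}
\inner{Lk}{k}=\inner{\Delta_Xk}{k}+2\Rm(k,k)-\inner{E(g,X)}{k\circ k}.
\end{equation}

From now on, $\D,W,L,Q$ refer to the background $(\bar g,\bar X)$. By Lemma \ref{lem:conn}(a), if $k\in\O(A)$ and $k'\in\O(A')$ with $A,A'\le\eps^{1/2}$, then for small $\eps$
\begin{equation}\label{eq:Q}
Q(k+k')-Q(k)\in\O\big((A+A')A'\rho^{-1}\big).
\end{equation}

\subsection{The linearized operator on the end}

On $\{\rho\ge2\}$, a symmetric $2$-tensor splits as
\begin{equation}\label{eq:split}
T=T_0\,d\rho^2+d\rho\otimes T_1+T_1\otimes d\rho+T_2,
\end{equation}
where $T_r$ is a $\rho$-dependent tensor of rank $r$ on $N$. Let $P$ act on each of the three components by
\[
P=\del_\rho+\Delta_{L,\gamma_\rho}=-\eps\big(\del_t-\Delta_{L,\gamma(t)}\big).
\]

\begin{lemma}\label{lem:LP}
If $T\in\O(A)$, then $LT-PT\in\O(A\rho^{-3/2})$ on $\{\rho\ge2\}$.
\end{lemma}
\begin{proof}
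Express $\Delta_LT$ in terms of $\nabla^0$ and $g_0$ using Lemma \ref{lem:conn}(a). Apart from $\Delta_{L,\gamma_\rho}T$ and $\del_\rho^2T\in\O(A\rho^{-2})$, every term contains one of the three differences estimated there, and lies in $\O(A\rho^{-3/2})$. Next, $\bar X=-(1+u)\del_\rho$ with $u\in\O(\rho^{-1})$. So $\Lie_{\bar X}T+\del_\rho T$ is a combination of $u\,\del_\rho T$ and $du\otimes T(\del_\rho,\cdot)$, which also lie in $\O(A\rho^{-3/2})$.
\end{proof}

\subsection{Ancient solutions of the linearized flow}

Let $(Z,\zeta(t))$ denote either $(\Sigma,h(t))_{t\le0}$ or $(N,\gamma(t))_{t\le-1}$. Consider time-dependent covariant tensors on $Z$ of a fixed rank $r\le2$, symmetric if $r=2$. Let $\S^b(Z)$ be the Fr\'echet space of smooth such tensors with
\[
|\nabla^i\del_t^ju|_{\zeta(t)}\le C_{ij}(1+|t|)^{-b-j-\frac i2}\qquad\text{for all }i,j\ge0.
\]
Put $b_0=1$ if $Z=N$ and $\Sigma$ is noncompact, and $b_0=0$ otherwise.

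\begin{proposition}\label{prop:ancient}
If $b_0<b<\nu$, then $\del_t-\Delta_L$ has a continuous linear right inverse $\S^{\nu+1}(Z)\to\S^b(Z)$.
\end{proposition}
\begin{proof}
We reduce the equation $(\del_t-\Delta_L)u=F$ to a recursion, and solve it by the Lyapunov--Perron method.

\emph{Step 1: the recursion.} If $Z=N$, extend $\theta_j$ and $\Psi_t$ by the identity on $\Sph^p$. By Lemma \ref{lem:periodic}, the flows $\zeta_j(t)=e^{-j}\theta_j^*\zeta(1-e^j(1-t))$, $t\in I$, converge uniformly with all derivatives to a self-similar flow $\zeta_*(t)$. Set
\[
u_j(t)=e^{-\frac{rj}2}\theta_j^*u\big(1-e^j(1-t)\big),\qquad F_j(t)=e^{j-\frac{rj}2}\theta_j^*F\big(1-e^j(1-t)\big).
\]
The equation becomes $(\del_t-\Delta_{L,\zeta_j})u_j=F_j$ on $Z\times I$, together with the matching conditions
\[
u_j(1-e)=e^{r/2}(\theta_{j+1}^{-1}\theta_j)^*u_{j+1}(0).
\]
All derivatives of $F_j$ are $O(e^{-\nu j})$.

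Fix $\alpha\in(0,1)$ and let $\mathfrak B$ be the space of $C^{2,\alpha}$ tensors on $(Z,\zeta_*(1-e))$. In terms of $v_j=u_j(1-e)\in\mathfrak B$, the problem reads
\begin{equation}\label{eq:rec}
v_j=T_jv_{j+1}+G_j,\qquad \norm{G_j}\le Ce^{-\nu j}.
\end{equation}
Here $T_j$ is the homogeneous evolution across $I$ for $\zeta_{j+1}$, followed by the matching map. By Schauder estimates, the evolution operators converge in norm on $\mathfrak B$ and are uniformly bounded into $C^4$. Hence $T_j$ converges in norm to the operator $T$ given by evolution along $\zeta_*$ followed by $e^{r/2}\Psi_{1-e}^*$.

\emph{Step 2: the essential spectral radius of $T$ is at most $e^{b_0}$.} If $Z$ is closed, then $T$ is compact. Otherwise, define $T^\circ$ in the same way as $T$, but omit the term $2\Rm_{h_*}(u)$ from $\Delta_Lu$ when $r=2$. Solutions of the modified equation satisfy
\[
(\del_t-\Delta)|u|\le \frac{b_0}{1-t}|u|,
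\]
the right-hand side coming from the curvature of $\Sph^p$ if it is present. The map $e^{r/2}\Psi_{1-e}^*$ preserves sup norms. So $T^\circ$ has norm at most $e^{b_0}$ on $C^0$. Since $T^\circ$ is bounded from $C^0$ to $\mathfrak B$, its spectral radius on $\mathfrak B$ is at most $e^{b_0}$.

If $u$ ranges over solutions with initial data in the unit ball of $\mathfrak B$, then the omitted terms $2\Rm_{h_*}(u)$ are bounded in $C^{2+\alpha,1+\alpha/2}(Z\times I)$ and tend to zero uniformly at spatial infinity. They therefore form a precompact subset of $C^{\alpha,\alpha/2}(Z\times I)$. By Duhamel's principle and Schauder estimates, $T-T^\circ$ is compact. This proves the claim.

\emph{Step 3: solving the recursion.} By Step 2, the spectrum of $T$ is discrete in $\{|z|>e^{b_0}\}$. Choose $b'\in(b,\nu)$ so that it misses the circle $|z|=e^{b'}$. Let $\Pi_{\rm in}$ and $\Pi_{\rm out}$ be the spectral projections for the inside and outside of this circle. The formula
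\[
v_j=\sum_{i\ge0}T^i\Pi_{\rm in}G_{j+i}-\sum_{i\ge1}T^{-i}\Pi_{\rm out}G_{j-i}
\]
gives a bounded right inverse for $(v_j)\mapsto(v_j-Tv_{j+1})$ on sequences indexed by $\mathbb Z$, with norm $\sup_je^{b'j}\norm{v_j}$. By a Neumann series, a bounded right inverse still exists if we replace $T$ by $T_j$ for all $j\ge j_0$, with $j_0$ large.

Setting $G_j=0$ for $j<j_0$, we solve \eqref{eq:rec} for $j\ge j_0$ with $\norm{v_j}\le Ce^{-b'j}$. This defines $u$ for very negative times, and we extend it forward by solving the initial value problem. Interior parabolic estimates give $u\in\S^{b}(Z)$. Each step is linear in $F$, and each seminorm of $u$ is bounded by finitely many seminorms of $F$.
\end{proof}

\begin{corollary}\label{cor:end}
Let $b_0<b<\nu$, with $b_0$ as defined for $Z=N$. If $F\in\O(\rho^{-1}\tau^{-\nu})$ is a symmetric $2$-tensor on $\{t\le-1\}$, then there is $u\in\O(\tau^{-b})$ on this set with $Pu=F$.
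\end{corollary}
\begin{proof}
On $\{t\le-1\}$, $\tau$ is comparable to $|t|=\eps\rho$. By scaling, a tensor \eqref{eq:split} belongs to $\O(\tau^{-b})$ exactly when $T_0$, $\eps^{1/2}T_1$ and $\eps T_2$ are bounded in $\S^b(N)$ uniformly in $\eps$. The equation is $(\del_t-\Delta_L)u=-\eps^{-1}F$, and $\eps^{-1}F\in\O(\tau^{-\nu-1})$. Apply Proposition \ref{prop:ancient} to each component.
\end{proof}

\subsection{A barrier}

For a function $u$ of $\rho$, set $\A u=u'+(1-R_B)u''+qu$. By \eqref{eq:bryant}, this equals $(\Delta_B+\nabla_{\nabla\rho}+q)u$.

\begin{lemma}\label{lem:barrier}
There are $\eta\in(0,1)$ and $c>0$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\A e^{-\eta\rho}\le-ce^{-\eta\rho}$.
\item For each $m\ge0$ and all sufficiently small $\eps$, there is a function $w(\rho)$, comparable to $\rho^{-9/8}\tau^{-m}$, with
\[
\A w\le-\Big(\frac c\rho+\frac m\sigma\Big)w,\qquad |w'|+|w''|\le \frac{Cw}{\rho}.
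\]
\end{enumerate}
\end{lemma}
\begin{proof}
We compute
\[
-e^{\eta\rho}\A e^{-\eta\rho}=(R_B-q)+(1-\eta)\big(\eta(1-R_B)-R_B\big).
\]
Where $R_B\le\frac14$, this is at least $\frac18(1-\eta)$ for any $\eta\in[\frac12,1)$. On the compact set $\{R_B\ge\frac14\}$, the function $R_B-q$ has a positive minimum. Taking $\eta$ close to $1$ proves (a).

Since $\rho q\to1$, we have $\A\rho^{-9/8}\le-\frac1{16}\rho^{-17/8}$ outside a compact set. By (a), for large $\Lambda$ the function $w_0=\rho^{-9/8}+\Lambda e^{-\eta\rho}$ satisfies $\A w_0\le-2cw_0/\rho$ everywhere, after decreasing $c$. Also $|w_0'|+|w_0''|\le Cw_0/\rho$. For $w=w_0\tau^{-m}$,
\[
\frac{\A w}{w}=\frac{\A w_0}{w_0}-\frac m\sigma+(1-R_B)\Big(\frac{m(m+1)}{\sigma^2}-\frac{2m}{\sigma}\frac{w_0'}{w_0}\Big).
\]
The last term is at most $C\eps/\rho$, which proves (b).
\end{proof}

\section{Top-level view of the proof of Theorem \ref{thm:main}}\label{sec:top}

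\subsection{Setup and the two steps}

With Section \ref{sec:sym} in mind, we allow one additional term to be prescribed at infinity.

\begin{definition}
A \textbf{slow mode} of rate $\mu\in[\frac14,\frac12]$ is a symmetric $2$-tensor $\xi\in\S^\mu(N)$ with $\del_t\xi=\Delta_{L,\gamma(t)}\xi$. If $\Sigma$ is noncompact, we allow only $\xi=0$. When $\xi=0$ we take $\mu=\frac12$.
\end{definition}

Fix a slow mode $\xi$, and a smooth cutoff $\chi(t)$ with $\chi=0$ near $[-1,\infty)$ and $\chi=1$ on $(-\infty,-2]$. Viewed as a tensor on $M$, $\eps\chi\xi$ lies in $\O(\eps^2\tau^{-\mu})$. Step (A) is the following theorem.

\begin{theorem}\label{thm:approx}
For each $m\geq0$ and all small $\eps$, there is a symmetric $2$-tensor $\bar k\in\O(\eps^{7/8}\tau^{-\mu})$ on $M$ with
\[
\bar k-\eps\chi\xi\in\O(\eps^{7/8}\tau^{-3\mu/2}),\qquad \D(\bar k)\in\O(\eps^{3/8}\rho^{-2}\tau^{-m-1}).
\]
\end{theorem}

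By \eqref{eq:shi}, there is $m\ge2$, depending only on the flow $h$, such that
\begin{equation}\label{eq:m}
2\Rm_H(k,k)\le m\sigma^{-1}|k|^2\qquad\text{for all symmetric }k.
\end{equation}
Step (C) is the following theorem.

\begin{theorem}\label{thm:exact}
Let $m$ satisfy \eqref{eq:m}, and let $\bar k$ be given by Theorem \ref{thm:approx}. For all sufficiently small $\eps$, there are a tensor $k$ and a function $f$ such that $g=\bar g+\bar k+k$ and $f$ form a strictly linearly stable steady gradient Ricci soliton. Moreover, $R+|\nabla f|^2=1$ and, for all $i\ge0$,
\begin{equation}\label{eq:final}
|\bar\nabla^ik|\le C_i\eps^{1/4}\rho^{-9/8}\tau^{-2},\qquad |f+\rho|+|d(f+\rho)|\le C\eps^{1/4}\rho^{-1/8}.
\end{equation}
\end{theorem}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\xi=0$ and let $(g_\eps,f_\eps)=(g,f)$. The argument below applies equally to any slow mode.

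Part (b) is immediate, and it implies that $g$ is complete. By Lemma \ref{lem:conn} and the bounds on $\bar k$ and $k$,
\begin{equation}\label{eq:curv}
|\Rm_g-\Rm_B-\Rm_H|\le C\eps^{1/4}\rho^{-1}.
\end{equation}
Ancient flows have nonnegative scalar curvature \cite{Chen}, so $R_H\ge0$, and the curvature bounds in (a) follow. If $|\Rm_g|\le r^{-2}$ on a ball of radius $r$ about $x$, then $r^2\le C\rho(x)$. So $g$ is noncollapsed by Lemma \ref{lem:conn}(c). This proves (a).

The function $|f|$ is comparable to $\rho$ and increases backward in time along the canonical flow. Shi's estimates therefore give $|\nabla^i\Rm_g|\le C_i\rho^{-1-i/2}$. Hence it suffices to identify the limiting metrics in (c) and (d) in $C^2$.

For large $c$, use the coordinate $z=c^{-1/2}(\rho-c)$. On any region where $z$ is bounded, Lemma \ref{lem:conn}(a), Theorem \ref{thm:approx} and \eqref{eq:final} give
\begin{equation}\label{eq:slab}
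c^{-1}g=dz^2+(\eps c)^{-1}\gamma(-\eps c)+O\big(c^{-1/8}+\eps^{7/8}(1+\eps c)^{-\mu}\big)\qquad\text{in }C^2.
\end{equation}
Letting $c\to\infty$ and using Lemma \ref{lem:periodic} proves (c). Here $x_0$ is arbitrary in case (I). In case (II) it is a minimum point of $\phi$, and so is fixed by $\Psi_t$.

Taking $c=\eps^{-1}$ in \eqref{eq:slab} shows that the flows in (d) converge at time $-1$ to $dz^2+\gamma(-1)$. Along the canonical flow, $0\le\frac{d}{dt}f\le1$. Thus, for fixed $t<0$ and within a fixed distance of the base point, the curvature of the rescaled flow is at most $C\max\{1,|t|^{-1}\}$ once $\eps$ is small. By Hamilton's compactness theorem \cite{Ham}, the flows subconverge to a complete Ricci flow on $(-\infty,0)$, with bounded curvature on compact time intervals. Two such flows that agree at one time coincide, by forward and backward uniqueness \cite{CZ,Kot}. So the limit is $dz^2+\gamma(t)$.
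\end{proof}

\section{Approximate solitons: proof of Theorem \ref{thm:approx}}\label{sec:approx}

For $\nu>0$, define the class of errors
\[
\E_\nu=\O(\eps^{3/8}\rho^{-2}\tau^{1-\nu}).
\]
On $\{t\le-1\}$, this class coincides with $\O(\eps^{11/8}\rho^{-1}\tau^{-\nu})$. An element of $\O(\eps^{3/8}\rho^{-2})$ supported in $\{t\ge-2\}$ belongs to every $\E_\nu$.

\subsection{The first correction}

The tensor $S_h=\del_t^2h-(\del_th)h^{-1}(\del_th)$ lies in $\S^2(\Sigma)$. By Proposition \ref{prop:ancient}, there is $\beta\in\S^{7/8}(\Sigma)$ with $(\del_t-\Delta_L)\beta=S_h$. Define a smooth tensor on all of $M$ by
\[
k_*=R_H\,d\rho^2+\beta(t).
\]
We have $S=\eps S_h$. The evolution equation of scalar curvature and the choice of $\beta$ give
\begin{equation}\label{eq:cancel}
R_H'+\Delta_HR_H=-2|\Ric_H|^2,\qquad \beta'+\Delta_{L,H}\beta=-S.
\end{equation}
By scaling,
\begin{equation}\label{eq:beta}
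|\nabla_H^i\del_\rho^jR_H|+|\nabla_H^i\del_\rho^j\beta|_H\le C_{ij}\,\sigma^{-\frac78-j-\frac i2}.
\end{equation}
In particular, $k_*\in\O(\sigma^{-7/8})=\O(\eps^{7/8}\tau^{-7/8})$.

\begin{lemma}\label{lem:first}
$\D(k_*)\in\E_{11/8}$.
\end{lemma}
\begin{proof}
Note that $\E_{11/8}=\O(\sigma^{-3/8}\rho^{-2})$, and write $\equiv$ for equality modulo this class. We repeatedly use $\sigma\ge\rho$.

By \eqref{eq:beta} and $\nabla^\times d\rho=\Ric_B$, we have $\nabla^\times k_*\in\O(\sigma^{-7/8}\vartheta)$. Expand $\Delta_Lk_*$ using $\bar\nabla=\nabla^\times+\Gamma$. By Lemma \ref{lem:conn}(b), every term involving $\Gamma$ or $\Rm_{\bar g}-\Rm_B-\Rm_H$ lies in $\O(\sigma^{-15/8}\vartheta)$. The same is true of $\Lie_{R_H\nabla\rho}k_*$. Since $\sigma^{-15/8}\vartheta\le2\sigma^{-3/8}\rho^{-2}$, we obtain
\[
Lk_*\equiv\big(\Delta_{L,B}+\Lie_{\nabla\rho}+\Delta_{L,H}\big)k_*.
\]
In $\Delta_{L,B}$ the point of $\Sigma$ is frozen, and in $\Delta_{L,H}$ the point of $B$ is frozen.

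On functions of $\rho$, the operator $\Delta_{L,B}+\Lie_{\nabla\rho}$ acts by $u\mapsto u'+|\nabla\rho|^2u''$. On symmetric $2$-tensors of $B$, it equals $\Delta_B+\nabla_{\nabla\rho}+2\Rm_B$. Differentiating \eqref{eq:bryant} gives $(\Delta_B+\nabla_{\nabla\rho})d\rho=0$. Hence
\[
(\Delta_{L,B}+\Lie_{\nabla\rho})\,d\rho^2=2\Ric_B\circ\Ric_B+2\Rm_B(d\rho^2)\in\O(\rho^{-2}),
\]
because the radial sectional curvatures are $O(\rho^{-2})$. After multiplication by $R_H$, this term is $\equiv0$. The terms containing $R_H''$ or $\beta''$, and the cross term $2R_H'\nabla_{\nabla\rho}(d\rho^2)$, are $\equiv0$ by \eqref{eq:beta}. With \eqref{eq:cancel} and Lemma \ref{lem:error}, we get
\[
Lk_*\equiv-2|\Ric_H|^2d\rho^2-S=E(\bar g,\bar X)-R_BS .
\]
Finally, $R_BS\in\O(\rho^{-1}\sigma^{-2})$ and, by \eqref{eq:Q}, $Q(k_*)\in\O(\sigma^{-7/4}\rho^{-1})$. Both are $\equiv0$, so the lemma follows from \eqref{eq:expand}.
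\end{proof}

\subsection{Improving the decay}

\begin{lemma}\label{lem:step}
Let $k\in\O(\eps^{7/8}\tau^{-\mu})$. Let $u\in\O(\eps^{11/8}\tau^{-b})$ be defined on $\{t\le-1\}$, where $b\ge\mu$. Then
\[
\D(k+\chi u)-\D(k)-\chi Pu\in\E_{b+\mu}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:expand}, the left-hand side equals
\[
(\del_\rho\chi)u+(L-P)(\chi u)+\big(Q(k+\chi u)-Q(k)\big).
\]
The first term lies in $\O(\eps^{19/8})$ and is supported where $1\le\eps\rho\le2$. So it belongs to every $\E_\nu$. The second lies in $\O(\eps^{11/8}\tau^{-b}\rho^{-3/2})$ by Lemma \ref{lem:LP}, and $\rho^{-1/2}\le C\tau^{-\mu}$. The third lies in $\O(\eps^{11/8}\tau^{-b-\mu}\rho^{-1})$ by \eqref{eq:Q}. The last two terms are supported in $\{t\le-1\}$, so they belong to $\E_{b+\mu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Start with $k=k_*+\eps\chi\xi$. If $\xi=0$, then $\D(k)\in\E_\nu$ with $\nu=\frac{11}8$ by Lemma \ref{lem:first}. Otherwise, apply Lemma \ref{lem:step} to $u=\eps\xi$, for which $Pu=0$. This gives $\D(k)\in\E_\nu$ with $\nu=2\mu$. In both cases,
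\begin{equation}\label{eq:induct}
k-\eps\chi\xi\in\O(\eps^{7/8}\tau^{-3\mu/2}),\qquad \D(k)\in\E_\nu,\qquad \nu\ge2\mu,\qquad \nu-\tfrac\mu2>b_0,
\end{equation}
where $b_0$ is the constant for $Z=N$.

Suppose that \eqref{eq:induct} holds, and let $b=\nu-\frac\mu2\ge\frac{3\mu}2$. Corollary \ref{cor:end} provides $u\in\O(\eps^{11/8}\tau^{-b})$ with $Pu=-\D(k)$ on $\{t\le-1\}$. By Lemma \ref{lem:step},
\[
\D(k+\chi u)\in(1-\chi)\D(k)+\E_{\nu+\mu/2}=\E_{\nu+\mu/2}.
\]
So \eqref{eq:induct} holds for $k+\chi u$, with $\nu$ increased by $\frac\mu2$. After finitely many steps, the number of which is independent of $\eps$, we reach $\nu\ge m+2$.
\end{proof}

\section{Exact solitons: proof of Theorem \ref{thm:exact}}\label{sec:exact}

We change the background to
\[
\tilde g=\bar g+\bar k,\qquad \tilde X=\bar X-W(\bar k),\qquad \tilde E=E(\tilde g,\tilde X)=-\D(\bar k),
\]
and write $\tilde\D,\tilde W,\tilde L,\tilde Q$ for the associated operators. The metric $\tilde g$ has bounded geometry and $\tilde X$ is bounded with all its derivatives, uniformly in $\eps$.

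Let $w$ be the barrier from Lemma \ref{lem:barrier}(b). Since $(\eps\rho)^{1/8}\le\tau$, Theorem \ref{thm:approx} gives
\begin{equation}\label{eq:Etilde}
|\bar\nabla^i\tilde E|\le C_i\eps^{1/4}\frac w\rho .
\end{equation}
Fix $\alpha\in(0,1)$. Using H\"older norms on the unit balls $U_x$ of $\tilde g$, set
\[
\norm{k}_2=\sup_x\frac{\norm{k}_{C^{2,\alpha}(U_x)}}{w(x)},\qquad
\norm{F}_0=\sup_x\frac{\rho(x)\norm{F}_{C^{\alpha}(U_x)}}{w(x)} .
\]

\subsection{The linear equation}

\begin{proposition}\label{prop:linear}
For small $\eps$ and every symmetric $2$-tensor $F$ with $\norm{F}_0<\infty$, there is a solution of $\tilde Lk=F$ on $M$ with $\norm{k}_2\le C\norm{F}_0$.
\end{proposition}
\begin{proof}
By \eqref{eq:harmonic} and Lemma \ref{lem:error},
\begin{equation}\label{eq:rho}
\Delta^{\tilde g}_{\tilde X}\rho=1+O(\eps^{7/8}\tau^{-\mu}\rho^{-1}),\qquad |\nabla\rho|^2_{\tilde g}=1-R_B+O(\eps^{7/8}).
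\end{equation}
Let $\tilde q$ be the sum of $|\tilde E|$ and the largest eigenvalue of $2\Rm_{\tilde g}$ on symmetric $2$-tensors. The estimate \eqref{eq:curv} holds for $\tilde g$ by Lemma \ref{lem:conn}. Together with Lemma \ref{lem:q}, \eqref{eq:m} and \eqref{eq:Etilde}, it gives
\[
\tilde q\le q+\frac m\sigma+\frac{C\eps^{1/4}}\rho .
\]
So by Lemma \ref{lem:barrier}(b) and \eqref{eq:rho}, for small $\eps$,
\begin{equation}\label{eq:super}
\Delta^{\tilde g}_{\tilde X}w+\tilde qw\le\A w+\Big(\frac m\sigma+\frac{C\eps^{1/4}}\rho\Big)w\le-\frac{c}{2}\,\frac w\rho .
\end{equation}

Let $\Omega\subset M$ be a smooth compact domain, and suppose that $\tilde Lk=F$ in $\Omega$ with $k=0$ on $\del\Omega$. By \eqref{eq:pairing} and Kato's inequality,
\[
\Delta^{\tilde g}_{\tilde X}|k|+\tilde q|k|\ge-|F|\qquad\text{wherever }k\ne0.
\]
If $\Lambda=\max|k|/w$ is positive, then $|k|-\Lambda w$ has an interior maximum equal to zero. At that point \eqref{eq:super} gives $-|F|\le-\frac c2\Lambda w/\rho$. Hence $|k|\le\frac2c\norm{F}_0\,w$.

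In particular, the Dirichlet problem on $\Omega$ has no kernel. It has Fredholm index zero, so it is solvable. Let $\Omega$ exhaust $M$. Interior Schauder estimates give a subsequential limit with the stated bound.
\end{proof}

\subsection{The nonlinear equation}

The function $\rho w$ is bounded. So for $\norm{k}_2$ and $\norm{k'}_2$ small, the structure of $\tilde Q$ gives
\begin{equation}\label{eq:Qtilde}
\norm{\tilde Q(k)-\tilde Q(k')}_0\le C\big(\norm{k}_2+\norm{k'}_2\big)\norm{k-k'}_2 .
\end{equation}
Put $k_0=0$. Given $k_i$, use Proposition \ref{prop:linear} to choose $k_{i+1}$ with
\[
\tilde L(k_{i+1}-k_i)=-\tilde\D(k_i),\qquad \norm{k_{i+1}-k_i}_2\le C\norm{\tilde\D(k_i)}_0 .
\]
Then $\tilde\D(k_{i+1})=\tilde Q(k_{i+1})-\tilde Q(k_i)$, and $\norm{\tilde\D(k_0)}_0\le C\eps^{1/4}$ by \eqref{eq:Etilde}. For small $\eps$, induction using \eqref{eq:Qtilde} shows that
\[
\norm{\tilde\D(k_i)}_0\le2^{-i}C\eps^{1/4},\qquad \norm{k_i}_2\le C'\eps^{1/4}.
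\]
Thus $k_i$ converges to a solution $k$ of $\tilde\D(k)=0$ with $\norm{k}_2\le C'\eps^{1/4}$. By elliptic regularity and \eqref{eq:Etilde}, $k$ is smooth and $|\bar\nabla^ik|\le C_i\eps^{1/4}w$. This is the first estimate in \eqref{eq:final}. The metric $g=\tilde g+k$ and the bounded vector field $Y=\tilde X-\tilde W(k)$ satisfy
\begin{equation}\label{eq:soliton}
2\Ric(g)+\Lie_Yg=0 .
\end{equation}

\subsection{The potential}

In the rest of this section, all operators are those of $g$. By \eqref{eq:harmonic}, \eqref{eq:rho} and $\tau^{-\mu}\le(\eps\rho)^{-1/8}$,
\begin{equation}\label{eq:rho2}
|\Delta_Y\rho-1|\le C\eps^{1/4}\rho^{-9/8},
\end{equation}
and the first derivatives of $\Delta_Y\rho$ obey the same bound. For small $\eps$, we have $\Delta_Y\rho\ge\frac12$ and $|\nabla\rho|^2\le2$. So the function $\omega=(\rho+10)^{-1/8}$ satisfies
\begin{equation}\label{eq:omega}
\Delta_Y\omega\le-C^{-1}\rho^{-9/8}.
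\end{equation}
Solve Dirichlet problems on an exhaustion of $M$, with multiples of $\pm\omega$ as barriers, and apply interior estimates. This gives a function $\psi$ with
\[
\Delta_Y\psi=\Delta_Y\rho-1,\qquad |\psi|+|\nabla\psi|\le C\eps^{1/4}\rho^{-1/8}.
\]
Let $f=\psi-\rho$. Then $\Delta_Yf=-1$, and the second estimate in \eqref{eq:final} holds.

\begin{lemma}\label{lem:gradient}
$Y=\nabla f$.
\end{lemma}
\begin{proof}
For a vector field $V$, let $\mathcal JV=\Delta_YV+\nabla_VY+\Ric(V)$. Applying $\div-\frac12d\tr$ to \eqref{eq:soliton} gives $\Delta Y+\Ric(Y)=0$, that is, $\mathcal JY=0$. The Bochner formula and \eqref{eq:soliton} give $\mathcal J\nabla f=\nabla\Delta_Yf=0$. So $V=Y-\nabla f$ satisfies $\mathcal JV=0$. Since $\inner{\nabla_VY}{V}=-\Ric(V,V)$, it follows that
\[
\Delta_Y|V|^2=2|\nabla V|^2\ge0 .
\]
Furthermore,
\[
|V|\le C\big(|R_H|+|g-\bar g|+|W(\bar k)|+|\tilde W(k)|+|\nabla\psi|\big),
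\]
so $V$ is bounded and tends to zero uniformly as $\rho\to\infty$.

Suppose that $V\not\equiv0$. For small $\delta>0$, the function $u=|V|^2-\delta\omega$ has a positive supremum, and $\rho$ is bounded along any maximizing sequence. The curvature and $Y$ are bounded. Hence the Omori--Yau maximum principle \cite{Yau} gives a maximizing sequence along which $\limsup\Delta_Yu\le0$. But $\Delta_Yu\ge\delta C^{-1}\rho^{-9/8}$ by \eqref{eq:omega}, a contradiction.
\end{proof}

Thus $\Ric+\nabla^2f=0$. Its trace and the equation $\Delta f-|\nabla f|^2=-1$ give $R+|\nabla f|^2=1$.

\subsection{Stability}

Let $q_g$ be the largest eigenvalue of $2\Rm_g$ on symmetric $2$-tensors. By \eqref{eq:curv} and \eqref{eq:m}, we have $q_g\le q+C\eps^{1/4}$. Let $u=e^{-\eta\rho}$. By Lemma \ref{lem:barrier}(a) and \eqref{eq:rho2}, for small $\eps$,
\[
\Delta_{\nabla f}u+q_gu\le\A u+C\eps^{1/4}u\le-\tfrac c2u .
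\]
Let $T$ be a compactly supported symmetric $2$-tensor. Multiply this inequality by $|T|^2u^{-1}e^{-f}$ and integrate by parts. Using Kato's inequality, we get
\[
\int_M\Big(q_g+\frac c2\Big)|T|^2e^{-f}\le\int_M\Big(\frac{2|T|}{u}\inner{\nabla|T|}{\nabla u}-\frac{|T|^2}{u^2}|\nabla u|^2\Big)e^{-f}\le\int_M|\nabla T|^2e^{-f}.
\]
So the soliton is strictly linearly stable. This completes the proof of Theorem \ref{thm:exact}. \qed

\section{Breaking symmetry: proofs of Theorems \ref{thm:nosym} and \ref{thm:homog}}\label{sec:sym}

\subsection{A family of slow modes}

Let $(\Sigma,h_\infty)$ be closed with $\Ric=\frac12h_\infty$, and let $h(t)=(1-t)h_\infty$. Let $p\ge3$, and set
\[
\lambda=\frac p{2(p-1)},\qquad \mu=1-\lambda\in\big[\tfrac14,\tfrac12\big),\qquad \gamma_\infty=2(p-1)g_{\Sph^p}+h_\infty .
\]
Let $\xi_0,\dots,\xi_p$ be divergence-free symmetric $2$-tensors on $\Sigma$ with $\Delta_L\xi_i=0$. Their traces are harmonic, and hence constant. With $x_0,\dots,x_p$ now denoting the coordinate functions on the unit sphere, define
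\[
\Xi=\sum_{i=0}^px_i\,\xi_i,\qquad \xi(t)=|t|^\lambda\,\Xi .
\]
On $(N,\gamma(t))$ we have $\Delta_L\Xi=-\lambda|t|^{-1}\Xi$, and $|\Xi|=O(|t|^{-1})$. So $\xi$ is a slow mode of rate $\mu$.

Let $(M,g,f)$ be the soliton that Theorems \ref{thm:approx} and \ref{thm:exact} produce from $\xi$, for a fixed small $\eps$. It satisfies Theorem \ref{thm:main}(a)--(c). From now on, constants may depend on $\eps$.

The tensor $\Xi$ is divergence-free on $(N,\gamma_\infty)$, and $\Delta_L\Xi=-\lambda\Xi$ there. The linearization of $\gamma\mapsto\Ric(\gamma)-\frac12\gamma$ at $\gamma_\infty$ in the direction $\Xi$ is therefore
\begin{equation}\label{eq:Theta}
\Theta=-\tfrac12\Delta_L\Xi-\tfrac12\nabla^2\tr\Xi-\tfrac12\Xi=-\tfrac\mu2\,\Xi-\tfrac12\nabla^2\tr\Xi .
\end{equation}

\begin{lemma}\label{lem:expansion}
Let $z=c^{-1/2}(\rho-c)$, $g_c=c^{-1}g$ and $s_c=\eps^{1+\lambda}c^{-\mu}$. As $c\to\infty$, uniformly on $[-1,1]\times N$,
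\[
s_c^{-1}\nabla\Ric(g_c)\to\nabla\Theta,\qquad s_c^{-1}\big(R(g_c)-\tfrac12\dim N\big)\to\tr\Theta .
\]
Moreover, $f_c:=-c^{-1/2}(f+c)$ converges to $z$ in $C^1$.
\end{lemma}
\begin{proof}
We estimate each part of $g=\bar g+\bar k+k$ in $C^3([-1,1]\times N)$. By \eqref{eq:bryantasy},
\[
c^{-1}\bar g=dz^2+\gamma_\infty+O(c^{-1/2}).
\]
By Theorem \ref{thm:approx}, $c^{-1}\bar k=s_c\Xi+O(c^{-3\mu/2})$. By \eqref{eq:final}, $c^{-1}k=O(c^{\frac32-\frac98-2})$. Since $\mu<\frac12$, we get
\[
g_c=dz^2+\gamma_\infty+s_c\big(\Xi+o(1)\big)\qquad\text{in }C^3.
\]
Both $\nabla\Ric$ and $R-\frac12\dim N$ are smooth functions of the $3$-jet of the metric, and both vanish at $dz^2+\gamma_\infty$. On product metrics $dz^2+\gamma$, they are the covariant derivative and the trace of $\Ric(\gamma)-\frac12\gamma$. Linearizing gives the two limits. The last claim follows from \eqref{eq:final}.
\end{proof}

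\subsection{Isometries}

\begin{proposition}\label{prop:isom}
Every isometry of $(M,g)$ preserves $f$. If $(M,g)$ has a nontrivial isometry, then $(N,\gamma_\infty)$ has a nontrivial isometry that preserves $\nabla\Theta$.
\end{proposition}
\begin{proof}
Let $G$ be the isometry group and let $\iota\in G$. The function $f\circ\iota-f$ has vanishing Hessian. If it were nonconstant, $M$ would split off a line, along which $R$ would be constant. This is impossible, because $R$ is positive and tends to zero at infinity. Since $f$ attains its maximum, it follows that $f\circ\iota=f$. As $f$ is proper, $G$ is a compact Lie group.

For large $c$, Lemma \ref{lem:expansion} shows that the level set $\{f_c=0\}$ is a graph over $N$ converging to $\{z=0\}$. The group $G$ acts effectively on it, since an isometry that fixes this hypersurface pointwise also fixes its normal $\nabla f$. So we obtain an effective action of $G$ on $N$.

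By Newman's theorem \cite[Chapter III, Section 9]{Bred}, there is $\delta>0$, depending only on $(N,\gamma_\infty)$, such that every effective action of a nontrivial compact Lie group on $N$ has an orbit of diameter at least $\delta$. Thus if $G$ is nontrivial, then for each large $c$ some $\iota_c\in G$ moves a point of $N$ by at least $\delta$.

The maps $\iota_c$ preserve $g_c$ and $f_c$, and $g_c$ converges in $C^3$. So they subconverge in $C^1_{\rm loc}$ to an isometry of $\big((-\frac12,\frac12)\times N,\,dz^2+\gamma_\infty\big)$ that preserves $z$. The limit has the form $\mathrm{id}\times\iota$, where $\iota$ is a nontrivial isometry of $N$. Each $\iota_c$ preserves $s_c^{-1}\nabla\Ric(g_c)$, so $\iota$ preserves $\nabla\Theta$ by Lemma \ref{lem:expansion}.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem \ref{thm:nosym}]
Write $n=p+1+4l$ with $3\le p\le6$ and $l\ge1$. A generic smooth cubic surface has no nontrivial automorphisms \cite{MM}. Complex conjugation acts antiholomorphically on the four-dimensional moduli space of cubic surfaces, so its fixed set is nowhere dense. We can therefore choose smooth cubic surfaces $\Sigma_1,\dots,\Sigma_l$ such that the only holomorphic or antiholomorphic diffeomorphisms $\Sigma_i\to\Sigma_j$ are the identity maps.

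By Tian's theorem \cite{Tian}, each $\Sigma_i$ has a K\"ahler--Einstein metric, which we normalize by $\Ric=\frac12h$. Let $(\Sigma,h_\infty)$ be their product. Each $\Sigma_i$ is simply connected with $b_2=7$, so it is irreducible. As it is not Ricci-flat, its only parallel $2$-forms are the multiples of the K\"ahler form. Any isometry $\Sigma_i\to\Sigma_j$ is thus holomorphic or antiholomorphic. By the de Rham decomposition theorem, the isometry group of $(N,\gamma_\infty)$ is $O(p+1)$, acting on the sphere alone.

The harmonic $2$-forms on $\Sigma$ have type $(1,1)$, and they span a space of dimension $7l\ge p+1$. If $\varpi$ is one of them, then $\varpi(\cdot,J\cdot)$ is symmetric and divergence-free. It lies in the kernel of $\Delta_L$, because the Lichnerowicz Laplacian on $2$-tensors commutes with the parallel operator $J$ and restricts to the Hodge Laplacian on forms. So we may choose $\xi_0,\dots,\xi_p$ linearly independent.

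The function $\tr\Xi$ depends only on the sphere factor. By \eqref{eq:Theta}, for $v$ tangent to $\Sph^p$,
\[
(\nabla_v\Theta)|_{T\Sigma\times T\Sigma}=-\frac\mu2\sum_{i=0}^pdx_i(v)\,\xi_i .
\]
An element of $O(p+1)$ that preserves $\nabla\Theta$ must therefore preserve every $dx_i$, and so is the identity. By Proposition \ref{prop:isom}, the soliton on the simply connected manifold $\R^{p+1}\times\Sigma$ has trivial isometry group. Its other properties follow from Theorem \ref{thm:main}(a) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homog}]
Take $p=3$, let $\Sigma$ be the round sphere $\Sph^{n-4}$, and let $\Xi=x_0h_\infty$. By \eqref{eq:Theta},
\[
\tr\Theta=\tfrac12(n-4)(\lambda-\mu)\,x_0=\tfrac14(n-4)\,x_0 .
\]
By Lemma \ref{lem:expansion}, the scalar curvature is nonconstant on every sufficiently distant level set of $f$. These level sets are connected, and isometries preserve them by Proposition \ref{prop:isom}. If an isometric action had cohomogeneity one, the same would be true for the compact group of all isometries. Its principal orbits are dense in $M$, so some of them would be distant level sets of $f$. The scalar curvature would be constant on these, a contradiction.
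\end{proof}

\end{document}
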